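\documentclass[11pt,a4paper]{amsart}

\usepackage[a4paper,margin=2.35cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\FL}{\mathcal{F}L}
\newcommand{\VN}{\operatorname{VN}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}

\title[Sharp Hausdorff--Young inequalities on compact Lie groups]{Sharp Hausdorff--Young inequalities for sets of small measure in compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the best Hausdorff--Young constant on a compact connected Lie group for functions supported on sets of small measure. It is the Babenko--Beckner constant in the least dimension of a nontrivial homogeneous space, and the convergence is uniform over all such groups. We deduce the corresponding sharp entropic uncertainty principle. The proof rests on a transference theorem for arbitrary sequences of unimodular groups, which also gives a sharp inverse form of Fournier's gap theorem.
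\end{abstract}

\maketitle

\section{Introduction}

The best constant in the Euclidean Hausdorff--Young inequality was found by Babenko \cite{Babenko} in 1961 for even conjugate exponents, and by Beckner \cite{Beckner} in 1975 for all exponents. Its derivative at $p=2$ is the entropic uncertainty principle conjectured by Hirschman \cite{Hirschman}.

Kunze \cite{Kunze} extended the inequality to unimodular groups in 1958. By work of Russo \cite{Russo} and Fournier \cite{Fournier}, the constant equals one exactly when there is a compact open subgroup, and otherwise stays uniformly below one. Klein and Russo \cite{KleinRusso} treated the Heisenberg groups for even conjugate exponents in 1978. In 2026, Qiu and Xiong \cite{QX} removed this restriction. Wu and Yang \cite{WY} then computed the constant for simply connected completely solvable groups and for semisimple groups with finite center; see also \cite{WYYoung} for Young's inequality.

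On a compact group the constant is one, because of the constant function. The question there is what happens for localized functions. Andersson \cite{Andersson}, Sj\"olin \cite{Sjolin} and Kamaly \cite{Kamaly} answered it on tori for supports of small \emph{diameter}. In 2019, Cowling, Martini, M\"uller and Parcet \cite{CMMP} did so on compact Lie groups for central functions, again with supports of small diameter. In both cases the limit is the Euclidean constant in dimension $\dim G$.

For an uncertainty principle the natural hypothesis is that the support has small \emph{measure}. Such a set need not lie near a point. It may follow a subgroup, or be equidistributed like a Bohr set. The analogous problem for product sets is the Breuillard--Green conjecture, proved by Jing, Tran and Zhang \cite{JTZSO3} for $SO(3)$ and by Machado \cite{Machado} in general. We solve the problem for the Fourier transform.

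Throughout, $1<p<2$, $q=\frac{p}{p-1}$ and $B_p=p^{\frac1{2p}}q^{-\frac1{2q}}$. Let $G$ be a unimodular group with left regular representation $\lambda$ and Plancherel trace $\tau$. Set
\begin{align*}
 \|f\|_{\FL^q(G)}=\|\lambda(f)\|_{L^q(\VN(G),\tau)},\qquad
 H_p(G)=\sup_{f\neq0}\frac{\|f\|_{\FL^q(G)}}{\|f\|_{L^p(G)}}\leq1 .
\end{align*}
If $G$ is compact and $\mu$ is its Haar probability measure, then $\|f\|_{\FL^q(G)}^q=\sum_{\pi\in\widehat G}d_\pi\|\pi(f)\|_{S^q}^q$, and we define
\begin{align*}
 H_p(G;m)=\sup\left\{\frac{\|f\|_{\FL^q(G)}}{\|f\|_{L^p(G)}}:\ 0<\mu(\{f\neq0\})\leq m\right\}.
\end{align*}
For a compact connected Lie group $G\neq\{e\}$, let
\begin{align*}
 d(G)=\min\{\dim(G/H):\ H\text{ is a proper closed subgroup of }G\}.
\end{align*}

\begin{theorem}\label{thm:compact}
For every $1<p<2$ and $\varepsilon>0$ there is $m>0$ such that every compact connected Lie group $G\neq\{e\}$ satisfies
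$$B_p^{d(G)}\leq H_p(G;m)\leq B_p^{d(G)}+\varepsilon .$$
In particular, $\lim_{m\downarrow0}H_p(G;m)=B_p^{d(G)}$, uniformly in $G$.
\end{theorem}

No symmetry of $f$ and no geometric property of its support is assumed. For $SO(3)$ the constant is $B_p^2$, whereas the central local constant of \cite{CMMP} is $B_p^3$. To our knowledge, Theorem \ref{thm:compact} is new for every nonabelian $G$, even when $q=4$.

For a bounded function $f$ on a compact group with $\|f\|_2=1$, define
\begin{align*}
 \mathcal E(f)=-\int_G|f|^2\log|f|^2\,d\mu-\sum_{\pi\in\widehat G}d_\pi\operatorname{Tr}\bigl(|\pi(f)|^2\log|\pi(f)|^2\bigr).
\end{align*}
The Hausdorff--Young inequality with constant one gives $\mathcal E(f)\geq0$.

\begin{theorem}\label{thm:entropy}
For every integer $D\geq1$ and every $\varepsilon>0$ there is $m>0$ with the following property. If $G$ is a compact connected Lie group with $d(G)\geq D$, and $f$ is bounded with $\|f\|_2=1$ and $\mu(\{f\neq0\})\leq m$, then
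$$\mathcal E(f)\geq D\log\frac e2-\varepsilon .$$
For each $G$ and each $m>0$, the infimum of $\mathcal E(f)$ over these $f$ is at most $d(G)\log\frac e2$.
\end{theorem}

Both theorems come from a general principle, Theorem \ref{thm:transference}. Along any sequence of unimodular groups, a limit of Hausdorff--Young ratios is controlled by the constant of a locally compact model of approximate subgroups on which the functions carry mass. The same principle identifies what makes any function exceed Beckner's constant.

\begin{theorem}\label{thm:gap}
For every $1<p<2$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $G$ be a second countable unimodular group with Haar measure $\mu$, and suppose that $\|f\|_p=1$ and $\|f\|_{\FL^q(G)}\geq B_p+\varepsilon$. Then there are a compact open subgroup $U$ and $x\in G$ such that
$$\int_{xU}|f|\,d\mu\geq\delta\,\mu(U)^{\frac1q}.$$
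\end{theorem}

The group $\R$ shows that the threshold $B_p$ cannot be lowered.

We use several ideas from earlier work. The analytic input is the extension argument of \cite{QX,WY}. Additive combinatorics was applied to near-extremizers of Fourier inequalities by Eisner and Tao \cite{EisnerTao} and by Christ \cite{Christ}, and our decomposition follows the pattern of concentration compactness \cite{Lions}. Locally compact models are due to Hrushovski \cite{Hrushovski}; see also \cite{BGT,Carolino}. They were applied to sets of small measure in \cite{JTZSO3}. Our construction of them uses the almost periodicity of convolutions, in the spirit of \cite{CrootSisask}. Machado's doubling theorem supplies the number $d(G)$, and we use the classical shrinking of commutators, as he does. The new steps are the decoupling of different approximate subgroups with constant one, the transfer of the $\FL^q$-norm to a model, and the proof that the models arising from compact groups are amenable.

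The argument is by compactness and gives no explicit value of $m$ or $\delta$. The quantitative models announced in \cite{JingTran} may be relevant to this. We do not describe all extremizing sequences, and we do not determine $H_p(G)$ for semisimple groups with infinite center, which \cite{WY} leaves open.

The paper is organized as follows. Section \ref{sec:prelim} states the results that we quote and derives the bounds needed for the limit groups. Section \ref{sec:models} constructs the models. Section \ref{sec:transference} proves the transference theorem and Theorem \ref{thm:gap}. Section \ref{sec:compact} proves Theorems \ref{thm:compact} and \ref{thm:entropy}, and Section \ref{sec:examples} lists examples.

\section{Preliminaries}\label{sec:prelim}

Locally compact groups are always second countable. For noncommutative $L^r$-spaces and their interpolation we refer to \cite{PisierXu}.

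\subsection{Fourier transform}

Let $G$ be unimodular and write $f^*(x)=\overline{f(x^{-1})}$. The ratio $\|f\|_{\FL^q}/\|f\|_p$ does not depend on the normalization of Haar measure. Plancherel's identity and H\"older's inequality give the dual estimate
\begin{align}\label{eq:dual}
 \|u\|_{L^q(G)}\leq H_p(G)\|\lambda(u)\|_p,\qquad u\in C_c(G).
\end{align}
For $T\in\VN(G)$ with $\|T\|_2<\infty$, define a finite measure $\nu_T$ on $[0,\|T\|_\infty^2]$ by
\begin{align*}
 \int\varphi\,d\nu_T=\tau\bigl(T^*T\varphi(T^*T)\bigr).
\end{align*}
It has no mass at $0$, and $\|T\|_r^r=\int s^{\frac r2-1}\,d\nu_T(s)$ for $1\leq r<\infty$. If $T=\lambda(f)$, then each moment of $\nu_T$ is the squared $L^2$-norm of an alternating convolution of $f$ and $f^*$.

\subsection{Subgroups and one-dimensional extensions}

The next lemma is due to Wu and Yang. Part (ii) is stated in \cite[Theorem 3.1]{WY} for completely solvable groups. We need it for general groups, so we recall the argument.

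\begin{lemma}\label{lem:extension}
Let $P$ be a unimodular group.
\begin{enumerate}[\rm(i)]
\item If $N$ is a closed unimodular subgroup of $P$, then $H_p(P)\leq H_p(N)$.
\item If $t:P\to\R$ is a continuous surjective homomorphism with kernel $N$, then $H_p(P)\leq B_pH_p(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Lemma 5.1]{WY}, the norm $\|f\|_{\FL^q(P)}$ is at most the $L^p(N\backslash P)$-norm of the $\FL^q(N)$-norms of the slices of $f$. This gives (i).

For (ii), write $\|\cdot\|=\|\cdot\|_{\FL^q(P)}$ and $\psi=\|\cdot\|^p$. The function $\psi$ is twice continuously differentiable away from $0$ \cite{PSTZ}, and \cite[Lemma 3.2]{QX} states that
\begin{align}\label{eq:hessian}
 D^2\psi(Y)[X,X]\geq(p-1)D^2\psi(Y)[iX,iX].
\end{align}
Let $0\neq f\in C_c(P)$, $Y=e^{-at^2+bt}f$ and $V(a,b)=\psi(Y)$. Multiplication by the character $e^{irt}$ preserves $\psi$. Differentiating twice in $r$ gives $D^2\psi(Y)[itY,itY]=D\psi(Y)[t^2Y]$. Hence \eqref{eq:hessian} yields
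\begin{align*}
 \partial_b^2V=D^2\psi(Y)[tY,tY]+D\psi(Y)[t^2Y]\geq pD\psi(Y)[t^2Y]=-p\,\partial_aV .
\end{align*}
A test function of $t$ is an integral of characters and so multiplies $\FL^q(P)$ boundedly. Thus these derivatives are $O(V)=O(e^{C|b|})$ for $a\geq0$. If $Z$ is a standard Gaussian variable, it follows that $a\mapsto\mathbb EV(a,\sqrt{2a/p}\,Z)$ is nondecreasing. After the substitution $b=2as$, this gives
\begin{align}\label{eq:window}
 \|f\|^p\leq\sqrt{\frac{pa}\pi}\int_\R\|e^{-a(t-s)^2}f\|^p\,ds,\qquad a>0 .
\end{align}

One-parameter subgroups lift through quotient maps \cite{MZ}, so $P=N\rtimes\R$, and the action preserves Haar measure on $N$. Put $f_s=f(\cdot,s)$. If we replace $f$ by $f_s\otimes1$ inside the integral in \eqref{eq:window}, the $p$-th root of the right side changes by at most
\begin{align*}
 \left(\sqrt{\frac{pa}\pi}\iint e^{-pa(t-s)^2}\|f_t-f_s\|_{L^p(N)}^p\,dt\,ds\right)^{\frac1p},
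\end{align*}
which tends to $0$ as $a\to\infty$. Interpolation between $q=2$ and $q=\infty$ gives $\|h\otimes k\|\leq\|h\|_{\FL^q(N)}\|\widehat k\|_{L^q(\R)}$; this is \cite[Theorem 3.4]{WY} with $\omega=0$. Finally, $(pa/\pi)^{\frac1{2p}}\|\widehat k\|_q=B_p$ for $k=e^{-a(\cdot-s)^2}$. Therefore $\|f\|\leq B_pH_p(N)\|f\|_p$.
\end{proof}

For a connected Lie group $P$ with maximal compact subgroup $P_c$, let $n(P)=\dim(P/P_c)$. If $N$ is a closed connected normal subgroup, then $n(P)=n(N)+n(P/N)$. If $P$ is noncompact, it contains a closed copy of $\R$. See \cite{Iwasawa} and \cite[Section 2]{JTZBM}.

By the Gleason--Yamabe theorem \cite{MZ}, every locally compact group $L$ has an open subgroup $L'$ and a compact normal subgroup $C$ of $L'$ such that $\overline L=L'/C$ is a connected Lie group.

\begin{lemma}\label{lem:limit-groups}
Let $L$ be unimodular and let $\overline L=L'/C$ be as above.
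\begin{enumerate}[\rm(i)]
\item If $\overline L$ is noncompact, then $H_p(L)\leq B_p$.
\item If a Levi subalgebra of the Lie algebra of $\overline L$ has only compact simple factors, then $H_p(L)\leq B_p^{n(\overline L)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage in $L'$ of a closed copy of $\R$ is an extension of $\R$ by $C$, and it is unimodular. Lemma \ref{lem:extension} gives (i).

In case (ii), the radical $R$ of $\overline L$ is cocompact, so $n(R)=n(\overline L)$. A nontrivial connected solvable Lie group maps onto $\R$ or $\mathbb T$ with connected kernel. Hence there is a chain $R=R_0\supset\cdots\supset R_s=\{e\}$ of closed connected groups, each normal in the previous one, with quotients $\R$ or $\mathbb T$. Exactly $n(\overline L)$ of the quotients are $\R$. The preimages of the $R_j$ in $L'$ are unimodular, since open subgroups and closed normal subgroups inherit unimodularity. Apply Lemma \ref{lem:extension} along these preimages and use $H_p(C)\leq1$.
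\end{proof}

\subsection{Approximate groups}

A \emph{$K$-approximate subgroup} is an open, relatively compact, symmetric set $A\ni e$ such that $A^2$ is covered by $K$ left translates of $A$. Then $\mu(A^k)\leq K^{k-1}\mu(A)$, and $A^k$ is a $K^k$-approximate subgroup. We quote three theorems.

\begin{lemma}[{Tao \cite[Section 5]{Tao}}]\label{lem:bsg}
For every $\kappa>0$ there is $K$ with the following property. Let $S$ be a relatively compact Borel set of positive measure in a unimodular group $G$, with $\|1_S*1_{S^{-1}}\|_2^2\geq\kappa\mu(S)^3$. Then there are a $K$-approximate subgroup $A$ and $x\in G$ such that $\mu(A)\leq K\mu(S)$ and $\mu(S\cap xA)\geq\mu(S)/K$.
\end{lemma}

This Balog--Szemer\'edi--Gowers theorem is stated in \cite{Tao} for open sets. The Borel case follows by outer regularity.

\begin{lemma}[{Machado \cite[Theorem 1.2]{Machado}}]\label{lem:machado}
Let $G\neq\{e\}$ be a compact connected Lie group and let $\varepsilon>0$. Every compact set $B\subset G$ of sufficiently small measure satisfies $\mu(B^2)\geq(2^{d(G)}-\varepsilon)\mu(B)$.
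\end{lemma}

\begin{lemma}[Carolino \cite{Carolino}]\label{lem:carolino}
For every $K$ there is $k$ with the following property. If $A$ is a $K$-approximate subgroup of a connected locally compact group $G$, then $A^k$ contains a compact normal subgroup $N$ of $G$ such that $G/N$ is a Lie group of dimension at most $k$.
\end{lemma}

Lemma \ref{lem:carolino} is needed only for the uniformity in $G$.

\section{Locally compact models}\label{sec:models}

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $i$ are taken along it, and a property holds \emph{for most $i$} if it holds on a member of the ultrafilter. Constants never depend on $i$.

Let $G_i$ be unimodular groups. An \emph{approximate sequence} is a sequence $(A_i)$ of $K$-approximate subgroups $A_i\subset G_i$ with $K$ fixed. In this section, Haar measures are normalized by $\mu_i(A_i)=1$. Let $\bA$ be the ultraproduct of the $A_i$, and let $\Gamma=\bigcup_k\bA^k$ be the group it generates.

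Let $\mathcal S$ be the space of sequences $(u_i)$ of Borel functions with $|u_i|\leq C1_{A_i^k}$ for some $C$ and $k$. It is closed under products, convolution, involution and translation by $\Gamma$. Each element of $\mathcal S$ defines a function $\gamma\mapsto\lim u_i(\gamma_i)$ on $\Gamma$. The supremum norm of this function is $\lim\sup_x|u_i(x)|$, as one sees by choosing nearly maximizing points.

A \emph{model} of $(A_i)$ is a homomorphism $\pi:\Gamma\to L$ with dense image in a locally compact group such that:
\begin{enumerate}[\rm(M1)]
\item $\pi(\bA)$ is relatively compact, and the preimage of each compact set lies in some $\bA^k$;
\item for each $u\in C_c(L)$ there is $(u_i)\in\mathcal S$, with every $u_i$ continuous, such that $\lim u_i(\gamma_i)=u(\pi\gamma)$ for all $\gamma\in\Gamma$.
\end{enumerate}
Any element of $\mathcal S$ satisfying the identity in (M2) is called a \emph{lift} of $u$. Two lifts differ by functions that tend uniformly to $0$.

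\begin{lemma}\label{lem:model-properties}
Let $\pi:\Gamma\to L$ be a model. Then $L$ is unimodular, and its Haar measure $|\cdot|$ can be normalized so that the following hold.
\begin{enumerate}[\rm(i)]
\item If $(u_i)$ lifts $u$, then $\|u\|_q=\lim\|u_i\|_q$ and $\|\lambda(u)\|_p\leq\lim\|\lambda(u_i)\|_p$.
\item Let $\bB$ be the ultraproduct of Borel sets $B_i$. If $\bB\supset\pi^{-1}(O)$ with $O$ open, then $\lim\mu_i(B_i)\geq|O|$. If $\bB\subset\pi^{-1}(F)$ with $F$ compact, then $\lim\mu_i(B_i)\leq|F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functional $u\mapsto\lim\int u_i\,d\mu_i$ is well defined, linear and positive on $C_c(L)$. It is at least $1$ on any $u\geq0$ that equals $1$ on $\pi(\bA)$. It is invariant under left and right translation by the dense subgroup $\pi(\Gamma)$. Hence it is integration against a two-sided Haar measure. Assertion (ii) follows from Urysohn's lemma and the regularity of this measure. The first part of (i) holds because $(|u_i|^q)$ lifts $|u|^q$.

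Let $(v_i)$ lift $v$. For $\gamma\in\Gamma$, the functions $x\mapsto u_i(x)v_i(x^{-1}\gamma_i)$ lift $\ell\mapsto u(\ell)v(\ell^{-1}\pi\gamma)$. Integrating, we see that $(u_i*v_i)$ lifts $u*v$. Also $(u_i^*)$ lifts $u^*$. Thus all moments of $\nu_{\lambda(u_i)}$ converge to those of $\nu_{\lambda(u)}$. The supports are uniformly bounded, so the measures converge weakly. Integrate $\min(s^{\frac p2-1},M)$ and let $M\to\infty$ to obtain the second part of (i).
\end{proof}

We need models that contain a prescribed function, including its oscillations.

\begin{lemma}\label{lem:model-existence}
Let $(w_i)$ be a finite linear combination of convolutions of three elements of $\mathcal S$. Then there are a model $\pi:\Gamma\to L$ and $u\in C_c(L)$ such that $(w_i)$ lifts $u$.
\end{lemma}

\begin{proof}
Let $\phi_i=1_{A_i}*1_{A_i}*1_{A_i}$, and let $w,\phi\in\ell^\infty(\Gamma)$ be the functions defined by $(w_i)$ and $(\phi_i)$. Since $\int\phi_i=1$ and $\mu_i(A_i^3)\leq K^2$, we have $\phi\neq0$.

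We first show that $\lambda(\bA^k)w$ and $\lambda(\bA^k)\phi$ are totally bounded in $\ell^\infty(\Gamma)$ for every $k$. Consider a triple convolution $a_i*b_i*c_i$. The translates $\lambda(x)a_i$, $x\in A_i^k$, lie in a ball of fixed radius in $L^2(A_i^{k'})$ for some $k'$. On this space, $h\mapsto h*b_i$ has Hilbert--Schmidt norm $\mu_i(A_i^{k'})^{1/2}\|b_i\|_2=O(1)$. So the image of the ball has an $\eta$-net whose cardinality does not depend on $i$. Since $\|h*c_i\|_\infty\leq\|h\|_2\|c_i\|_2$, the translates of $a_i*b_i*c_i$ by $A_i^k$ have uniform $O(\eta)$-nets of bounded cardinality. This property passes to the ultraproduct.

Let $X\subset\ell^\infty(\Gamma)$ be the closed span of the left translates of $w$ and $\phi$. It is separable. Let $\pi(\gamma)=\lambda(\gamma)|_X$, and let $L$ be the closure of $\pi(\Gamma)$ in the group of surjective linear isometries of $X$ with the strong topology. This is a second countable topological group. The set $\pi(\bA^k)$ is symmetric and has relatively compact orbits in $X$. A sequence in it therefore has a subsequence that converges strongly together with its inverses. So $\pi(\bA^k)$ is relatively compact in $L$.

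The set $O=\{\ell\in L:\|\ell\phi-\phi\|<\|\phi\|\}$ is a neighborhood of the identity. If $\pi(\gamma)\in O$, then the supports of $\phi$ and $\lambda(\gamma)\phi$ meet, and so $\gamma\in\bA^6$. Thus $O\subset\overline{\pi(\bA^6)}$, and $L$ is locally compact. Every compact set is covered by finitely many translates $\pi(\gamma)O$, which gives (M1).

For $\xi\in X$, the function $\widetilde\xi(\ell)=(\ell^{-1}\xi)(e)$ is continuous on $L$, and
\begin{align}\label{eq:evaluation}
 \widetilde\xi(\ell\,\pi\gamma)=(\ell^{-1}\xi)(\gamma),\qquad\ell\in L,\ \gamma\in\Gamma .
\end{align}
In particular $\widetilde w\circ\pi=w$ and $\widetilde\phi\circ\pi=\phi$. By density of $\pi(\Gamma)$, both $\widetilde w$ and $\widetilde\phi$ vanish outside some $\overline{\pi(\bA^k)}$. So $u=\widetilde w$ belongs to $C_c(L)$ and is lifted by $(w_i)$.

It remains to prove (M2). Let $\mathcal B$ be the self-adjoint algebra generated by the two-sided $\pi(\Gamma)$-translates of $\widetilde w$ and $\widetilde\phi$. Its elements have continuous lifts. It vanishes at no point, and it separates points by \eqref{eq:evaluation}. Hence it is dense in $C_0(L)$.

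Given $v\in C_c(L)$, choose $\chi\in\mathcal B$ positive on the support of $v$, and then $b_n\in\mathcal B$ with $\|\chi b_n-v\|_\infty\leq2^{-n}$. The functions $\chi b_n$ have continuous lifts $(v_i^n)$ supported in $A_i^k$, with $k$ independent of $n$. For each $n$, most $i$ satisfy $\|v_i^j-v_i^{j+1}\|_\infty\leq2^{1-j}$ for all $j\leq n$. Let $n(i)$ be the largest $n\leq i$ for which this holds, or $1$ if there is none. Then $(v_i^{n(i)})$ lifts $v$.
\end{proof}

\section{The transference theorem}\label{sec:transference}

\begin{theorem}\label{thm:transference}
Let $G_i$ be unimodular groups with Haar measures $\mu_i$. Let $f_i\in L^p(G_i)$ have compact support and norm one, and suppose that
$$\lim\|f_i\|_{\FL^q(G_i)}>c>0 .$$
Then there are an approximate sequence $(A_i)$, points $x_i\in G_i$ and a constant $C$ such that:
\begin{enumerate}[\rm(i)]
\item for most $i$, we have $\mu_i(A_i)\leq C\mu_i(\{f_i\neq0\})$ and $\int_{x_iA_i}|f_i|\,d\mu_i\geq C^{-1}\mu_i(A_i)^{\frac1q}$;
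\item some model $L$ of $(A_i)$ satisfies $H_p(L)>c$.
\end{enumerate}
\end{theorem}

Call a sequence of functions $(f_i)$ a \emph{bubble on $(x_iA_i)$} if $(A_i)$ is an approximate sequence and
\begin{align*}
 |f_i|\leq C\mu_i(A_i)^{-\frac1p}\,1_{x_iA_i}.
\end{align*}
We decompose a given sequence into bubbles, estimate one bubble, and add the estimates without loss.

\subsection{Extraction of a bubble}

\begin{lemma}\label{lem:extraction}
For every $\eta>0$ there is $K=K(p,\eta)$ with the following property. Let $G$ be unimodular, and let $f$ have compact support, $\|f\|_p\leq1$ and $\|f\|_{\FL^q}\geq\eta$. Then there are a $K$-approximate subgroup $A$, a point $x$ and a Borel set $E\subset xA$ such that
$$\mu(A)\leq K\mu(\{f\neq0\}),\qquad|f|\leq K\mu(A)^{-\frac1p}\ \text{on }E,\qquad\int_E|f|^p\,d\mu\geq K^{-1}.$$
\end{lemma}

\begin{proof}
Let $S_k=\{2^k\leq|f|<2^{k+1}\}$ and $f_k=f1_{S_k}$. By real interpolation between $p=1$ and $p=2$, the map $\lambda$ is bounded from the Lorentz space $L^{p,q}(G)$ to $L^q(\VN(G))$, with a bound depending only on $p$. Hence, for every set $I$ of indices,
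\begin{align*}
 \Bigl\|\sum_{k\in I}f_k\Bigr\|_{\FL^q}\leq C_p\Bigl(\sum_{k\in I}\|f_k\|_p^q\Bigr)^{\frac1q}\leq C_p\sup_{k\in I}\|f_k\|_p^{1-\frac pq}.
\end{align*}
Choose $\beta>0$ with $C_p\beta^{1-p/q}\leq\eta/2$. At most $\beta^{-p}$ indices have $\|f_k\|_p>\beta$. So some $k$ satisfies
\begin{align*}
 \|f_k\|_p\geq\|f_k\|_{\FL^q}\geq\eta_1:=\tfrac12\eta\beta^p .
\end{align*}

The statement is unchanged if $\mu$ is rescaled and $f$ is multiplied by the constant that preserves $\|f\|_p$. After doing so we may assume $\mu(S_k)=1$. Then $\eta_1/2\leq|f|\leq2$ on $S_k$, and $T=\lambda(f_k)$ has $\|T\|_2,\|T\|_\infty\leq2$. By H\"older's inequality,
\begin{align*}
 \|T\|_q^q\leq\|T\|_\infty^{q-4}\|T\|_4^4\quad(q\geq4),\qquad
 \|T\|_q^q\leq\|T\|_2^{4-q}\|T\|_4^{2q-4}\quad(q\leq4).
\end{align*}
Thus $\|T\|_4$ is bounded below in terms of $p$ and $\eta$. Since
\begin{align*}
 \|T\|_4^4=\|f_k*f_k^*\|_2^2\leq16\|1_{S_k}*1_{S_k^{-1}}\|_2^2,
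\end{align*}
Lemma \ref{lem:bsg} applies to $S_k$. Take $E=S_k\cap xA$ and enlarge $K$.
\end{proof}

\subsection{The estimate for one bubble}

\begin{proposition}\label{prop:one-bubble}
Let $(f_i)$ be a bubble on $(x_iA_i)$, and suppose that $H_p(L)\leq c$ for every model $L$ of $(A_i)$. Then
$$\lim\|f_i\|_{\FL^q}\leq c\lim\|f_i\|_p .$$
\end{proposition}

\begin{proof}
After translating and rescaling, we may assume that $x_i=e$, $\mu_i(A_i)=1$ and $(f_i)\in\mathcal S$. The operators $T_i=\lambda(f_i)$ are bounded in operator norm and in $L^2$. So the measures $\nu_{T_i}$ have a weak limit $\nu$ on a compact interval $[0,M]$, and
\begin{align*}
 I:=\lim\|f_i\|_{\FL^q}^q=\int s^{\frac q2-1}\,d\nu(s).
\end{align*}

Let $Q$ be a real polynomial, and define $w_i$ by $\lambda(w_i)=T_iT_i^*T_i\,Q(T_i^*T_i)$. Then $(w_i)$ is a linear combination of triple convolutions, and
\begin{align*}
 \langle f_i,w_i\rangle=\int sQ(s)\,d\nu_{T_i}(s),\qquad
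 \|\lambda(w_i)\|_p^p=\int s^{\frac{3p}2-1}|Q(s)|^p\,d\nu_{T_i}(s).
\end{align*}
Both integrands are continuous on $[0,M]$. By Lemma \ref{lem:model-existence}, $(w_i)$ lifts a function $u\in C_c(L)$ on some model $L$. Lemma \ref{lem:model-properties} (i) and \eqref{eq:dual} give
\begin{align*}
 \lim\|w_i\|_q=\|u\|_q\leq c\|\lambda(u)\|_p\leq c\lim\|\lambda(w_i)\|_p .
\end{align*}
By H\"older's inequality,
\begin{align}\label{eq:polynomial}
 \int sQ(s)\,d\nu\leq c\lim\|f_i\|_p\left(\int s^{\frac{3p}2-1}|Q(s)|^p\,d\nu\right)^{\frac1p}.
\end{align}
This inequality does not involve $L$, so it extends to all real $Q\in C[0,M]$ by uniform approximation.

Take $Q(s)=s^{\frac q2-2}\chi(s)$, where $0\leq\chi\leq1$ is continuous and vanishes near $0$. Since $pq=p+q$, the two integrands in \eqref{eq:polynomial} become $s^{\frac q2-1}\chi$ and $s^{\frac q2-1}\chi^p$. Letting $\chi\uparrow1$ on $(0,M]$, we obtain $I\leq c\lim\|f_i\|_p\,I^{1/p}$, which is the assertion.
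\end{proof}

\subsection{Decoupling of bubbles}

Say that $(x_iA_i)$ and $(x_i'A_i')$ are \emph{linked} if, for some $k$,
\begin{align}\label{eq:linked}
 \lim\frac{\mu_i\bigl(x_iA_i^k\cap x_i'A_i'^{\,k}\bigr)}{\sqrt{\mu_i(A_i)\mu_i(A_i')}}>0 .
\end{align}

\begin{lemma}\label{lem:merge}
The sum of two bubbles on linked sequences $(x_iA_i)$ and $(x_i'A_i')$ is a bubble on a sequence $(x_iA_i'')$ with $\mu_i(A_i'')\leq C\mu_i(A_i)$.
\end{lemma}

\begin{proof}
We omit $i$, and all statements are for most $i$. The intersection $E$ in \eqref{eq:linked} has measure $O(\mu(A))$ and $O(\mu(A'))$. So $\mu(E)$, $\mu(A)$ and $\mu(A')$ are comparable. Take $z\in E$ and put $D=z^{-1}E\subset A^{2k}\cap A'^{\,2k}$.

We have $\mu(AD)\leq C\mu(D)$. A maximal disjoint family of sets $aD$, $a\in A$, therefore has bounded cardinality. It shows that boundedly many left translates of $DD^{-1}\subset A'^{\,4k}$ cover $A$. Hence boundedly many left translates of $A'$ cover $A$, and conversely.

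Each of $AA$, $AA'$, $A'A$ and $A'A'$ is now covered by boundedly many left translates of $A\cup A'$. So $A\cup A'$ is an approximate subgroup with a bounded constant. Since $x'\in xA^kA'^{\,k}$, we may take $A''=(A\cup A')^{2k+1}$.
\end{proof}

\begin{proposition}\label{prop:decoupling}
If $(f_i^1),\dots,(f_i^J)$ are bubbles on pairwise unlinked sequences, then
$$\lim\Bigl\|\sum_{j=1}^Jf_i^j\Bigr\|_{\FL^q}^p\leq\sum_{j=1}^J\lim\|f_i^j\|_{\FL^q}^p .$$
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and consider first one bubble $(f_i)$ on $(x_iA_i)$. Put $a_i=\mu_i(A_i)$, $g_i=a_i^{-1/q}f_i$ and $T_i=\lambda(g_i)$. Then $|g_i|\leq Ca_i^{-1}1_{x_iA_i}$. Hence $\|T_i\|_\infty\leq C$, and the measures $a_i\nu_{T_i}$ have mass at most $C^2$. Let $\nu$ be their weak limit.

Choose points $0<s_0<\cdots<s_r$ that are not atoms of $\nu$, with $s_r>C^2$. Put $I_k=[s_{k-1},s_k)$. With $T_i=V_i|T_i|$ the polar decomposition, define
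\begin{align*}
 U_{ik}=V_i1_{I_k}(T_i^*T_i),\qquad R_i=a_i^{\frac1q}\sum_{k:\,\nu(I_k)>0}\sqrt{s_{k-1}}\;U_{ik}.
\end{align*}
Then $\|R_i\|_q\leq\|f_i\|_{\FL^q}$. If $s_0$ is small and all ratios $s_k/s_{k-1}$ are close to $1$, then
\begin{align}\label{eq:step}
 \lim\|\lambda(f_i)-R_i\|_q\leq\varepsilon .
\end{align}
From now on we retain only the indices $k$ with $\nu(I_k)>0$. For these, $a_i\|U_{ik}\|_2^2$ tends to $\int_{I_k}s^{-1}\,d\nu\in(0,\infty)$.

For a polynomial $Q$, the choice of the endpoints gives
\begin{align*}
 \lim a_i\|U_{ik}-T_iQ(T_i^*T_i)\|_2^2=\int\bigl|s^{-\frac12}1_{I_k}(s)-Q(s)\bigr|^2\,d\nu(s),
\end{align*}
and this can be made arbitrarily small. The operator $a_i^{1/2}T_iQ(T_i^*T_i)$ is convolution by a function bounded by $C_Qa_i^{-1/2}1_{x_iA_i^l}$, where $l=2\deg Q+1$.

Now perform this construction for each bubble, and add a superscript $j$. For $j\neq j'$, the convolution kernels just described have inner product tending to $0$, since the limit in \eqref{eq:linked} vanishes for every $k$. For fixed $j$, the partial isometries $U_{ik}^j$ have mutually orthogonal initial projections and mutually orthogonal final projections. So the Gram matrix in $L^2$ of the finite system $\{U_{ik}^j/\|U_{ik}^j\|_2\}_{j,k}$ tends to the identity.

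Put $t_{ik}^j=\|U_{ik}^j\|_2^2$ and $\Lambda_i(z)=\sum_{j,k}z_{jk}U_{ik}^j$. We have
\begin{align*}
 \|\Lambda_i(z)\|_\infty\leq\sum_j\max_k|z_{jk}|,\qquad
 \|\Lambda_i(z)\|_2\leq(1+o(1))\Bigl(\sum_j\sum_k|z_{jk}|^2t_{ik}^j\Bigr)^{\frac12}.
\end{align*}
Complex interpolation of these mixed norms with parameter $2/q$ gives
\begin{align*}
 \|\Lambda_i(z)\|_q\leq(1+o(1))\Bigl(\sum_j\Bigl(\sum_k|z_{jk}|^qt_{ik}^j\Bigr)^{\frac pq}\Bigr)^{\frac1p}.
\end{align*}
The inner sum equals $\|\sum_kz_{jk}U_{ik}^j\|_q^q$. Therefore $\|\sum_jR_i^j\|_q^p\leq(1+o(1))\sum_j\|R_i^j\|_q^p$. Use \eqref{eq:step} and let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transference}]
Choose $\eta>0$ with $\lim\|f_i\|_{\FL^q}>c+\eta$. Apply Lemma \ref{lem:extraction} to $f_i$, remove $f_i1_E$, and repeat as long as the remainder has $\FL^q$-norm at least $\eta$. Each step removes at least $1/K$ from $\int|f_i|^p$, so there are at most $K$ steps. Their number is the same for most $i$.

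The pieces removed are bubbles. By Lemma \ref{lem:merge}, we may merge linked bubbles until none remain. We obtain
\begin{align*}
 f_i=f_i^1+\cdots+f_i^J+r_i,\qquad\|r_i\|_{\FL^q}\leq\eta ,
\end{align*}
where the $f_i^j$ are restrictions of $f_i$ to disjoint sets. They form bubbles on pairwise unlinked sequences $(x_i^jA_i^j)$, with $\mu_i(A_i^j)\leq C\mu_i(\{f_i\neq0\})$. By Proposition \ref{prop:decoupling},
\begin{align*}
 \sum_j\lim\|f_i^j\|_{\FL^q}^p>c^p\geq c^p\sum_j\lim\|f_i^j\|_p^p .
\end{align*}
So some $j$ satisfies $\lim\|f_i^j\|_{\FL^q}>c\lim\|f_i^j\|_p$. Proposition \ref{prop:one-bubble} gives (ii) for this $j$. The Hausdorff--Young inequality gives $\lim\|f_i^j\|_p>0$, and then (i) follows from $\|f_i^j\|_1\geq\|f_i^j\|_p^p\,\|f_i^j\|_\infty^{1-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose that the theorem fails for some $\varepsilon$. After restricting counterexamples to compact sets and renormalizing, we obtain compactly supported $f_i$ on groups $G_i$ with $\|f_i\|_p=1$, $\|f_i\|_{\FL^q}\geq B_p+\varepsilon/2$, and
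\begin{align}\label{eq:no-coset}
 \int_{xU}|f_i|\,d\mu_i\leq i^{-1}\mu_i(U)^{\frac1q}
\end{align}
for all $x$ and all compact open subgroups $U$. Theorem \ref{thm:transference} with $c=B_p$ gives $(x_iA_i)$ and a model $\pi:\Gamma\to L$ with $H_p(L)>B_p$. By Lemma \ref{lem:limit-groups} (i), $L$ has a compact open subgroup $L'$.

Let $(u_i)$ be a continuous lift of $1_{L'}$. Its values approach $\{0,1\}$ uniformly, so $U_i=\{|u_i|\geq1/2\}$ is compact and open for most $i$. The ultraproduct of the $U_i$ is the group $\pi^{-1}(L')$. Hence $U_i$ is a subgroup for most $i$. By Lemma \ref{lem:model-properties} (ii), $\mu_i(U_i)/\mu_i(A_i)$ has a finite positive limit. By (M1), boundedly many left cosets of $U_i$ cover $A_i$. Now Theorem \ref{thm:transference} (i) contradicts \eqref{eq:no-coset}.
\end{proof}

\section{Compact Lie groups}\label{sec:compact}

\subsection{Models of small approximate subgroups}

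\begin{proposition}\label{prop:compact-models}
Let $G_i$ be compact connected Lie groups with $d(G_i)\geq D$. Let $(A_i)$ be an approximate sequence with $\mu_i(A_i)/\mu_i(G_i)\to0$. Then every model $\pi:\Gamma\to L$ of $(A_i)$ satisfies $H_p(L)\leq B_p^D$.
\end{proposition}

\begin{proof}
Normalize $\mu_i(A_i)=1$. By Lemma \ref{lem:carolino}, there are compact normal subgroups $N_i\subset A_i^k$ with $\dim(G_i/N_i)\leq k$. Up to isomorphism there are finitely many compact connected Lie groups of each dimension. So we may identify $G_i/N_i$ with a fixed group $G$ for most $i$. This group is nontrivial because $\mu_i(N_i)/\mu_i(G_i)\to0$, and $d(G)\geq D$. (If all $G_i$ are equal, one can take $N_i=\{e\}$.)

Let $C_0$ be the closure of the image under $\pi$ of the ultraproduct of the $N_i$. It is a compact normal subgroup of $L$. The Gleason--Yamabe theorem for $L/C_0$ gives $L'\supset C\supset C_0$ with $\overline L=L'/C$ a connected Lie group. Let $\Gamma'=\pi^{-1}(L')$, and let $\overline\pi:\Gamma'\to\overline L$ be the induced homomorphism. Its image is dense.

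Let $u\in C_c(\overline L)$ be real, and regard it as a function on $L$ vanishing outside $L'$. Averaging a real continuous lift over $N_i$ gives an $N_i$-invariant continuous lift $(u_i)$. The sets $B_i=\{u_i\geq1/2\}$ are then compact and $N_i$-invariant, and their ultraproduct satisfies
\begin{align}\label{eq:sandwich}
 \overline\pi^{-1}(\{u>1/2\})\subset\bB\subset\overline\pi^{-1}(\{u\geq1/2\}).
\end{align}
By Lemma \ref{lem:limit-groups} (ii), it suffices to prove the following two steps.

\smallskip
\noindent\emph{Step 1: $n(\overline L)\geq D$.}
Let $\overline L_c$ be a maximal compact subgroup. Give $\overline L/\overline L_c$ an invariant Riemannian metric, with base point $o$. The function $\rho(\ell)=\dist(\ell o,o)$ is proper and subadditive on $\overline L$. Let $v(r)$ be the volume of a ball of radius $r$.

Take $u=\max(0,1-\frac\rho{2r})$ in \eqref{eq:sandwich}. Then $\bB\supset\overline\pi^{-1}(\{\rho<r\})$ and $\bB^2\subset\overline\pi^{-1}(\{\rho\leq2r\})$. Lemma \ref{lem:model-properties} (ii) gives
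\begin{align*}
 \lim\frac{\mu_i(B_i^2)}{\mu_i(B_i)}\leq\frac{v(2r)}{v(r)} .
\end{align*}
The images of the $B_i$ in $G$ are compact, their measures tend to $0$, and they have the same doubling ratios as the $B_i$. By Lemma \ref{lem:machado}, the left side is at least $2^D$. The right side tends to $2^{n(\overline L)}$ as $r\downarrow0$.

\smallskip
\noindent\emph{Step 2: a Levi subalgebra of the Lie algebra $\mathfrak l$ of $\overline L$ has no noncompact simple factor.}
Suppose that $\mathfrak s$ is such a factor, and let $\mathfrak r$ be the radical of $\mathfrak l$. The algebra $\mathfrak s$ is also a quotient of $\mathfrak l$. Let $\sigma:\overline L\to\operatorname{Aut}(\mathfrak s)$ be the adjoint action on this quotient. We claim that
\begin{align}\label{eq:normal}
 \text{every closed normal subgroup $M$ of $\overline L$ with $\sigma(M)\neq\{1\}$ contains $\exp\mathfrak s$.}
\end{align}
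Indeed, the Lie algebra $\mathfrak m$ of $M$ is an ideal containing $(\operatorname{Ad}z-1)\mathfrak l$ for all $z\in M$. So it has nonzero image in the quotient $\mathfrak s$. Its image in the semisimple algebra $\mathfrak l/\mathfrak r$ therefore contains the factor $\mathfrak s$, that is, $\mathfrak s\subset\mathfrak m+\mathfrak r$. The image of $\mathfrak s$ in $\mathfrak l/\mathfrak m$ is then solvable, hence zero. This proves \eqref{eq:normal}.

Embed $G$ in a unitary group. For $x\in G_i$, let $|x|$ be the operator norm distance from the image of $x$ in $G$ to the identity. Then
\begin{align}\label{eq:length}
 |xy|\leq|x|+|y|,\qquad|x^{-1}|=|yxy^{-1}|=|x|,\qquad|[x,y]|\leq2|x||y| .
\end{align}
Since $\mathfrak s$ is noncompact, there are $X,E\in\mathfrak s$ with $E\neq0$ and $[X,E]=-E$. Put $y=\exp E$. Then $\sigma(y)\neq1$, and $\exp(tX)\,y\exp(-tX)\to e$ as $t\to\infty$.

Choose a real $u\in C_c(\overline L)$ with $u(y)=1$ and support in $\{\sigma\neq1\}$, and form the sets $B_i$ of \eqref{eq:sandwich}. For most $i$, the set $B_i$ is nonempty. It is also disjoint from $N_i$, because $u_i(e)\to0$. So
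\begin{align*}
 m_i=\min_{x\in B_i}|x|>0 .
\end{align*}

We show that $m_i\to0$. For $\eta>0$, let $\Gamma_\eta=\{\gamma\in\Gamma':\lim|\gamma_i|\leq\eta\}$, and let $Z_\eta$ be the closure of $\overline\pi(\Gamma_\eta)$. As $G$ is compact, finitely many left translates of $\Gamma_\eta$ cover $\Gamma'$. Hence finitely many translates of the closed set $Z_\eta$ cover $\overline L$, and $Z_\eta$ has an interior point. Thus $Z_{2\eta}\supset Z_\eta Z_\eta^{-1}$ is a neighborhood of $e$. By \eqref{eq:length} and density, it is invariant under conjugation by $\overline L$. So it contains $y$. By \eqref{eq:sandwich}, $\Gamma_{2\eta}$ meets $\bB$, and therefore $\lim m_i\leq2\eta$.

Take $x_i\in B_i$ with $|x_i|=m_i$. They define $x\in\Gamma'$ with $\sigma(\overline\pi x)\neq1$. Let $\Lambda$ be the normal subgroup of $\Gamma'$ generated by $x$. By \eqref{eq:normal}, the closure of $\overline\pi(\Lambda)$ contains $\exp\mathfrak s$. The closure of $\overline\pi([\Lambda,\Lambda])$ is then a closed normal subgroup on which $\sigma$ is nontrivial. By \eqref{eq:normal} again, it contains $y$. Hence some $\gamma\in[\Lambda,\Lambda]$ belongs to $\bB$.

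This element is a finite product of commutators of finite products of conjugates of $x^{\pm1}$. By \eqref{eq:length}, $m_i\leq|\gamma_i|\leq Cm_i^2$ for most $i$. This contradicts $0<m_i\to0$ and completes the proof.
\end{proof}

\subsection{Tubes around a subgroup}

The lower bound is a contraction argument of the kind used in \cite{CMMP,WY}.

\begin{proposition}\label{prop:tubes}
Let $G$ be a compact connected Lie group, let $H$ be a closed subgroup of codimension $d\geq1$, and let $m>0$. Among bounded $H$-bi-invariant functions $f$ with $\|f\|_2=1$ and $\mu(\{f\neq0\})\leq m$, we have
$$\sup\frac{\|f\|_{\FL^q}}{\|f\|_p}\geq B_p^d,\qquad\inf\mathcal E(f)\leq d\log\frac e2 .$$
\end{proposition}

\begin{proof}
Give $G/H$ an invariant Riemannian metric, with base point $o$. Let $0\neq F\in C_c(\R^d)$ be nonnegative and radial, and let $g_r(x)$ be the value of $F$ at radius $\dist(xo,o)/r$. Then $g_r=g_r^*$ is $H$-bi-invariant and is supported on a set of measure $O(r^d)$.

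Rescale Haar measure so that it projects to $r^{-d}$ times Riemannian volume. This changes neither the Hausdorff--Young ratio nor $\mathcal E$, provided that functions are renormalized in $L^2$ and the Fourier entropy is written as $-\tau(|T|^2\log|T|^2)$ with $T=\lambda(f)$.

In normal coordinates at $o$, dilated by $1/r$, the distance converges locally uniformly to the Euclidean distance, and the density of the measure converges to $1$. Hence, in these coordinates, $g_r^{*k}\to F^{*k}$ uniformly for each $k$, with bounded supports. The operators $S_r=\lambda(g_r)$ are self-adjoint and uniformly bounded, and
\begin{align*}
 \tau(S_r^{2k})=g_r^{*2k}(e)\longrightarrow F^{*2k}(0)=\int_{\R^d}\widehat F^{\,2k},\qquad k\geq1 .
\end{align*}
So $\int\varphi\,d\nu_{S_r}\to\int\widehat F^{\,2}\varphi(\widehat F^{\,2})$ for every continuous $\varphi$.

Use $\varphi(s)=s^{q-1}$, $s$ and $s\log s$. It follows that the Hausdorff--Young ratio and the entropy sum of $f_r=g_r*g_r$ converge to those of $F*F$ on $\R^d$. Finally, let $F$ increase to a Gaussian. These Euclidean quantities then tend to $B_p^d$ and $d\log\frac e2$.
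\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Proposition \ref{prop:tubes} gives the lower bound for every $m$. Suppose that the upper bound fails for some $\varepsilon$. Then there are groups $G_i$ and functions $f_i$ with
\begin{align*}
 \|f_i\|_p=1,\qquad\mu_i(\{f_i\neq0\})\leq i^{-1},\qquad\|f_i\|_{\FL^q}>B_p^{d(G_i)}+\varepsilon ,
\end{align*}
where $\mu_i(G_i)=1$. Choose $D_0$ with $B_p^{D_0}<\varepsilon/2$. For most $i$, the integer $\min(d(G_i),D_0)$ has a constant value $D$. Then $d(G_i)\geq D$ and $\lim\|f_i\|_{\FL^q}>B_p^D$.

Theorem \ref{thm:transference} gives an approximate sequence with $\mu_i(A_i)\to0$ and a model $L$ with $H_p(L)>B_p^D$. This contradicts Proposition \ref{prop:compact-models}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
The last assertion is part of Proposition \ref{prop:tubes}. Let $f$ be as in the statement and put $E=\{f\neq0\}$. Interpolate the map $\lambda$ between $L^p(E)$ and $L^2(E)$. For $\frac12<t\leq\frac1p$, we obtain
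\begin{align*}
 \log\|\lambda(f)\|_{\frac1{1-t}}-\log\|f\|_{\frac1t}\leq\frac{t-\frac12}{\frac1p-\frac12}\log H_p(G;m).
\end{align*}
The left side vanishes at $t=\frac12$, and its right derivative there is $-\mathcal E(f)\in[-\infty,\infty)$. Hence
\begin{align*}
 \mathcal E(f)\geq\frac{-\log H_p(G;m)}{\frac1p-\frac12}.
\end{align*}
As $p\uparrow2$, the quotient $-\log B_p/(\frac1p-\frac12)$ tends to $\log\frac e2$. Fix $p$ so that $D$ times this quotient exceeds $D\log\frac e2-\frac\varepsilon2$. Then use Theorem \ref{thm:compact} to choose $m$ such that $\log H_p(G;m)\leq D\log B_p+\frac\varepsilon2(\frac1p-\frac12)$ whenever $d(G)\geq D$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Tori and simple groups}

Every torus has $d(G)=1$. So the constant for supports of small measure is $B_p$ in all dimensions, while it is $B_p^{\dim G}$ for supports of small diameter. For simple groups, $d(G)$ depends only on the Lie algebra. Its values are classical; see the appendix of \cite{Machado}.

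\begin{table}[htbp]
\centering
\small
\begin{tabular}{@{}llll@{}}
\hline
$G$ & largest proper subgroup (locally) & $d(G)$ & $\lim_{m\downarrow0}H_p(G;m)$\\
\hline
$SU(n)$, $n\geq2$, $n\neq4$ & $U(n-1)$ & $2n-2$ & $B_p^{2n-2}$\\
$SU(4)$ & $Sp(2)$ & $5$ & $B_p^5$\\
$SO(n)$, $n=3$ or $n\geq5$ & $SO(n-1)$ & $n-1$ & $B_p^{n-1}$\\
$Sp(n)$, $n\geq2$ & $Sp(n-1)\times Sp(1)$ & $4n-4$ & $B_p^{4n-4}$\\
$G_2$ & $SU(3)$ & $6$ & $B_p^6$\\
$F_4$ & $\operatorname{Spin}(9)$ & $16$ & $B_p^{16}$\\
$E_6$ & $F_4$ & $26$ & $B_p^{26}$\\
$E_7$ & $E_6\times U(1)$ & $54$ & $B_p^{54}$\\
$E_8$ & $E_7\times SU(2)$ & $112$ & $B_p^{112}$\\
\hline
\end{tabular}
\caption{Compact simple groups.}
\end{table}

\subsection{Spheres}

Let $n=2$ or $n\geq4$, and give $S^n=SO(n+1)/SO(n)$ its invariant probability measure. Write $f=\sum_\ell f_\ell$ for the expansion in spherical harmonics, and let $d_\ell$ be the dimension of the space of harmonics of degree $\ell$. The Fourier coefficients of $f$ on $SO(n+1)$ have rank at most one. So for every $\varepsilon>0$ and every $f$ whose support has sufficiently small measure,
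\begin{align*}
 \Bigl(\sum_\ell d_\ell^{\,1-\frac q2}\|f_\ell\|_2^q\Bigr)^{\frac1q}\leq(B_p^n+\varepsilon)\|f\|_p .
\end{align*}
If moreover $f$ is bounded and $\|f\|_2=1$, then
\begin{align*}
 -\int_{S^n}|f|^2\log|f|^2+\sum_\ell\|f_\ell\|_2^2\log\frac{d_\ell}{\|f_\ell\|_2^2}\geq n\log\frac e2-\varepsilon .
\end{align*}
Both constants are optimal, because the functions in Proposition \ref{prop:tubes} are zonal.

\end{document}
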